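\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\cores}{\operatorname{cor}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\Qb}{\overline{\mathbb Q}_\ell}
\newcommand{\Zl}{\mathbb Z_\ell}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newtheorem*{known}{Theorem}
\newtheorem*{main}{Main Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\title[Tate--Shafarevich groups and cyclic algebras]
{Tate--Shafarevich groups and the cyclicity of division algebras on surfaces}
\author{Claude}
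\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F22, 16K50, 11G35, 14C25}
\keywords{Brauer groups, Tate--Shafarevich groups, cyclic algebras,
Tate conjecture, monodromy}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime, and assume that Jacobians over global fields of
characteristic $p$ have finite Tate--Shafarevich groups. We prove that every
central simple algebra of degree prime to $p$ over the function field of a
surface over $\overline{\F}_p$ is cyclic. There is no restriction on the
surface, on the ramification, or on the power of $2$ dividing the degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime, let $k$ be an algebraic closure of $\F_p$, and let $F$
be the function field of a surface over $k$. The letter $n$ will denote a
positive integer prime to $p$. We fix compatible primitive roots of unity
$\zeta_n\in k$. For $a,b\in F^*$ we write $(a,b)_n\in\Br(F)$ for the class of
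the algebra with generators $i,j$ and relations $i^n=a$, $j^n=b$,
$ji=\zeta_nij$, and we call such a class a \emph{symbol}. A central simple
$F$-algebra of degree $n$ is cyclic exactly when its class is a symbol.

The field $F$ is obtained by extension of constants from a smooth, projective,
geometrically connected curve $X_K$ over a global field $K$ of characteristic
$p$. Let $A$ be the Jacobian of $X_K$ and let $X$ be a regular proper model,
which is a smooth projective surface over a finite field. The following result
is contained in \cite[\S4]{Gr} and \cite[\S5]{Ta}.

\begin{known}[Artin, Grothendieck, Tate]
The group $\Sha(A)$ is finite if and only if $\Br(X)$ is finite. In that case,
for every prime $\ell\ne p$, each class in $H^2(X_k,\Ql(1))$ fixed by Frobenius
is a $\Ql$-linear combination of divisor classes.
\end{known}

We will work under the standard finiteness conjecture.

\smallskip
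\noindent\textbf{(H)}\quad\emph{$\Sha(A)$ is finite for every curve $X_K$ over a
global field of characteristic $p$.}
\smallskip

\noindent
Any smooth projective surface over a finite field becomes a model $X$ as above
after a finite extension of constants and a blowing up. Hence (H) implies the
Tate conjecture for divisors on all such surfaces in characteristic $p$.

The formulas of Milne \cite{Mi}, Gonz\'alez-Avil\'es \cite{GA} and Geisser
\cite{Ge} express the order of $\Br(X)$ through that of $\Sha(A)$. They count
Brauer classes, and one would also like to know which algebras represent these
classes. In dimension one the answer is the theorem of Albert, Brauer, Hasse and
Noether: every central simple algebra over a global field is cyclic. In
dimension two the degree of the algebras is known \cite{dJ}.

\begin{known}[de Jong]
A class of order $n$ in $\Br(F)$ is represented by a division algebra of
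degree $n$.
\end{known}

Whether this division algebra is cyclic is a much finer question. For prime $n$
it is a case of Albert's cyclicity problem; see \cite{ABGV}. The answer is
classical for $n=2,3$, and for $n=4$ it follows from \cite{RST}. Cyclicity is
also known for some local analogues of $F$, namely over henselian surfaces
\cite{FS} and, in prime degree different from the residue characteristic, over
$p$-adic curves \cite{Sa}. We show that the finiteness of Tate--Shafarevich
groups settles the question for $F$ in all degrees prime to $p$.

\begin{main}
Assume \textup{(H)}. Let $F$ be the function field of a surface over $k$ and let
$n$ be prime to $p$. Then every element of $\Br(F)$ killed by $n$ is a symbol
$(a,b)_n$.
\end{main}

Combining this with the Merkurjev--Suslin theorem, and with Albert's theorem
that $p$-algebras are Brauer equivalent to cyclic algebras
\cite[Ch.~VII]{Al}, we get

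\begin{cor}
Assume \textup{(H)}. Every central simple $F$-algebra of degree prime to $p$ is
cyclic, and every element of $K_2(F)/n$ is a single Steinberg symbol. Every
element of $\Br(F)$ is split by a cyclic extension of $F$.
\end{cor}

\begin{cor}
If $F$ carries a noncyclic division algebra of degree prime to $p$, then some
Jacobian over a global field of characteristic $p$ has an infinite
Tate--Shafarevich group.
\end{cor}

The first ingredient of the proof is a way of splitting a given class $\xi$ by a
dihedral extension. We move a cover of the surface in a family with large
orthogonal monodromy and approximate an $\ell$-adic lift of $\xi$ by a Tate
class. This use of the Tate conjecture goes back to Schoen \cite{Sc}; see also
\cite{SS}. The idea of killing a Brauer class on a special member of a family of
covers is found in \cite{dJ} and \cite{Be}. We compute the monodromy by Katz's
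method of moments \cite{Ka}.

For odd $n$ this is enough, since dihedral algebras of odd degree are cyclic
\cite{RS,MT}. For even $n$ a dihedral splitting field of $\xi$ shows only that
$2\xi$ is a symbol. The second ingredient removes the factor $2$. We write the
given class as $(g,f)_n+2\xi$. We then use only those dihedral extensions for
which $(g,f)_n$ and $2\xi$ are corestrictions of symbols with a common slot. These
extensions form a nonlinear family, which is still large enough for the
monodromy argument.

The result is conditional, and we prove no new case of (H). Its other limitations
are listed in Section 3.

\section{Preliminaries}

From now on $\ell\neq p$ is a prime and $n>1$ is a power of $\ell$. Cohomology
is \'etale, and we fix an isomorphism $\Qb\simeq\mathbb C$. A \emph{nodal} curve
is a reduced curve with at most ordinary double points.

We begin with a special case of the Rosset--Tate formula \cite{RT}; compare
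\cite{MT}.

\begin{lem}\label{cor}
Let $F'=F(a)$ be a quadratic extension with $a^2-Ta+1=0$, $T\in F$. Then
$\cores_{F'/F}(a,b)_n$ is a symbol for every $b\in F'^*$. For $f\in F^*$ we have
\[
\cores_{F'/F}(a,1-fa)_n=(1-Tf+f^2,\,f)_n .
\]
\end{lem}

\begin{proof}
Since $a$ has norm $1$, the projection formula gives $\cores(a,x)_n=0$ for
$x\in F^*$. Also $(a,a)_n=(a,-1)_n=0$. Write $b=x+ya$ with $x,y\in F$. If $xy=0$
the corestriction is zero. Otherwise the Steinberg relation
$(-ya/x,\,b/x)_n=0$ gives $(a,b/x)_n=(b/x,-y/x)_n$, whence
\[
\cores(a,b)_n=\bigl(N_{F'/F}(b)/x^2,\,-y/x\bigr)_n. \qedhere
\]
\end{proof}

For a $k$-variety $Z$, let
\[
\kappa\colon H^2(Z,\Ql(1))\to H^2(Z,\Ql/\Zl(1))\to\Br(k(Z))
\]
be the natural map. It kills the classes coming from $H^2(Z,\Zl(1))$ and, for
smooth $Z$, the $\Ql$-linear combinations of divisor classes. For smooth $Z$ its
image lies in $\Br(Z)$.

\begin{lem}\label{affine}
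Let $U$ be a smooth connected affine surface over $k$.
\begin{enumerate}
\item[(a)] Every $\xi\in\Br(U)$ killed by $\ell^e$ equals $\kappa(\eta/\ell^e)$
for some $\eta\in H^2(U,\Zl(1))$.
\item[(b)] If $\pi\colon Z\to U$ is finite, flat and generically \'etale, then
the trace map $\pi_*\colon H^2(Z,\Zl(1))\to H^2(U,\Zl(1))$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
An affine $k$-scheme of dimension $d$ has cohomological dimension at most $d$.
Thus $H^2(U,\Zl(1))\to H^2(U,\mu_{\ell^e})$ is onto, and (a) follows from the
Kummer sequence. For (b) it suffices, by the same remark and Nakayama's lemma, to
use coefficients $\F_\ell$. The kernel of the trace $\pi_*\F_\ell\to\F_\ell$ has
no $H^3$. Its cokernel is supported in dimension at most one, so it has no $H^2$.
\end{proof}

Let $\theta$ be the polynomial of degree $n$ with
$\theta(z+z^{-1})=z^n+z^{-n}$. The cover $\theta\colon\A^1\to\A^1$,
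$t=\theta(w)$, has the $z$-line as its Galois closure, with dihedral group of
order $2n$. The inertia groups at $t=\pm2$ are generated by reflections. Over the
henselization at $t=\infty$ the cover $\theta$ is the Kummer cover $z^n=1/t$, and
it is \'etale elsewhere. We have
\[
\theta_*\Qb=\Qb\oplus\bigoplus_{\rho\in R}\cC_\rho .
\]
Here $R$ consists of the irreducible two-dimensional representations of the
dihedral group and, if $n$ is even, of the quadratic character belonging to
$\sqrt{t+2}$. These representations are self-dual and pairwise nonisomorphic. As
the source of $\theta$ is an affine line,
\begin{equation}\label{acyc}
H^*_c(\A^1,\cC_\rho)=0\qquad(\rho\in R).
\end{equation}

Let $S$ be a smooth projective surface with function field $F$. Let $T\in F$ be
such that $L=F[w]/(\theta(w)-T)$ is a field. Let $Y$ be the normalization of $S$
in $L$ and let $\widetilde Y\to Y$ be a resolution.

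A point of $Y$ is \emph{rationally smooth} if its fibre in $\widetilde Y$ has
$H^1(-,\Ql)=0$. Toric singularities have this property. If all points of $Y$ have
it, then $H^2(Y,\Ql)$ injects into $H^2(\widetilde Y,\Ql)$, and $Y$ and its open
subsets satisfy Poincar\'e duality with coefficients $\Ql$.

We call a closed point $P\in S$ \emph{acyclic} if exactly one point of $Y$ lies
over it and this point is rationally smooth.

\begin{lem}\label{local}
Suppose that, in the strict henselization of $S$ at $P$, there are coordinates
$x,y$, a unit $c$ and integers $i>0$, $j\ge0$ for which one of the following
holds.
\begin{enumerate}
\item $1/T=c\,x^iy^j$, with $\ell\nmid i$.
\item $1/T=c\,x^i(x-y^2)$, with $i\equiv-1\pmod n$.
\item $1/T=c\,x^iy^j(x-y)$, with $i\equiv j\equiv-1\pmod n$.
\item $T=y/x^i$.
\item $T=c\,x^{-i}(1-y^n/x^j)$, with $n\mid i$ and $\ell\nmid j$.
\end{enumerate}
Then $P$ is acyclic. In cases \textup{(4)} and \textup{(5)} each of the curves
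$T=2$ and $T=-2$ has exactly one branch at $P$.
\end{lem}

\begin{proof}
Units are $n$-th powers. Along the locus where $1/T$ is regular and vanishes, on
any blowing up of $S$, the cover is the normalization of $z^n=1/T$.

We use two remarks. First, extracting an $n$-th root of a monomial which is not
an $\ell$-th power gives a finite map of toric surfaces, and this map is
bijective on the sets of orbits. Case (1) follows. Second, let $S_1\to S$ be a
sequence of blowings up over $P$, and let $Y_1$ be the normalization of $S_1$ in
$L$. If the fibre of $Y_1$ over $P$ is a tree of unibranch rational curves along
which $Y_1$ is rationally smooth, then $P$ is acyclic, by the Leray spectral
sequence.

In case (3), blow up once. The function $1/T$ has order $\equiv-1\pmod n$ on the
exceptional curve, and all points of this curve are of type (1).

In case (2), blow up twice, so that $\sigma=1-y^2/x$ becomes a morphism to
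$\mathbb P^1$. It is a coordinate on the second exceptional curve and equals $1$
on the first. The cover is $z^n=\sigma$. It is smooth, and its fibre over $P$ is
the $z$-line with $n$ lines attached.

In case (4), blow up $i$ times along $y=0$. This gives a chain whose last curve
has $T$ as a coordinate, while $T=\infty$ on the others. Over $T=\infty$ the
cover is toric, so the preimage of that part of the chain is a chain. Over the
rest of the last curve $T$ is smooth, and the preimage of this curve is the
$w$-line. The branches $T=\pm2$ meet the last curve once each.

In case (5), make a toric blowing up on which $\sigma=y^n/x^j$ is a morphism.
Since $j$ is prime to $n$, $\sigma$ is a coordinate on one curve $\Gamma$ of the
exceptional chain, and it is $0$ or $\infty$ on the others. The point $\sigma=1$
of $\Gamma$ is of type (4). At every other point of the chain $1/T$ vanishes and
the cover is $z^n=1-\sigma$. This cover is split over $\sigma=0$, and over
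$\sigma=\infty$ it is the toric cover $z^n=\sigma$. So the fibre over $P$ is the
$z$-line with chains attached, and $Y_1$ is rationally smooth along it. The curves
$T=\pm2$ meet the chain only at the point of type (4).
\end{proof}

The next two lemmas concern monodromy. We use the following theorem of Guralnick
and Tiep \cite[Theorem 1.4]{GT}. Let $V$ be a nondegenerate quadratic space of
dimension at least $5$ over $\mathbb C$, and let $G\subset\operatorname O(V)$ be
a closed subgroup with reductive identity component. If the $G$-invariants in
$V^{\otimes8}$ have the same dimension $105$ as the
$\operatorname O(V)$-invariants, then $G\supset\SO(V)$.

\begin{lem}\label{moments}
Let $B$ be a smooth geometrically connected variety over $\F_q$. Let $V_\rho$
\textup{($\rho\in R$)} be lisse $\Qb$-sheaves on $B$, pure of weight $0$ and of
odd rank, each with a nondegenerate symmetric pairing. View their Frobenius
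traces as random variables on $B(\F_Q)$, where $Q=q^\nu$. Suppose that, as
$\nu\to\infty$, their joint moments of order at most $26$ tend to those of
independent standard real Gaussian variables. Then the ranks are at least $5$,
and the geometric monodromy group of $\bigoplus V_\rho$ contains
$\prod\SO(V_\rho)$.
\end{lem}

\begin{proof}
Let $W$ be lisse and pure of weight $0$. By the trace formula and \cite{De}, the
average of its Frobenius traces over $B(\F_Q)$ differs by $O(Q^{-1/2})$ from the
trace of Frobenius on the geometric coinvariants of $W$. If this average
converges, its limit is therefore the dimension of that space. Also, by
\cite{De}, the geometric monodromy group has reductive identity component.

The $26$th Gaussian moment is $1\cdot3\cdots25>3^{26}$, so each rank exceeds $3$
and is thus at least $5$. The eighth Gaussian moment is $105$, so the monodromy
group of $V_\rho$ contains $\SO(V_\rho)$.

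The Lie algebra of the full monodromy group thus surjects onto each of the simple
algebras $\mathfrak{so}(V_\rho)$. If it is not their product, then by Goursat's
lemma its image in some $\mathfrak{so}(V_\rho)\times\mathfrak{so}(V_{\rho'})$,
$\rho\ne\rho'$, is the graph of an isomorphism. This graph is stable under
monodromy, so $\wedge^2V_\rho\simeq\wedge^2V_{\rho'}$ geometrically. Then
$V_\rho^{\otimes2}\otimes V_{\rho'}^{\otimes2}$ has at least two independent
invariants, whereas the corresponding Gaussian moment is $1$.
\end{proof}

\begin{lem}\label{fixed}
Let $V$ be a $\Ql$-vector space such that
$V\otimes\Qb=\bigoplus_{\rho\in R}V_\rho$, where the $V_\rho$ are nondegenerate
quadratic spaces of odd dimension at least $5$. Let
$\Gamma\subset\operatorname{GL}(V)$ be a compact subgroup of
$\prod\operatorname O(V_\rho)$ whose Zariski closure contains
$G=\prod\SO(V_\rho)$. Let $v\in V$ and let $\Lambda\subset V$ be a lattice. Then
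$\Gamma$ has a nonempty open subset each element of which fixes a vector in
$v+\Lambda$.
\end{lem}

\begin{proof}
The group $G$ is the identity component of the Zariski closure of $\Gamma$, so it
is defined over $\Ql$. It is semisimple, so the $\ell$-adic Lie algebra of
$\Gamma$ equals that of $G$. Hence $\Gamma\cap G(\Ql)$ is open in both $\Gamma$
and $G(\Ql)$.

Moving $v$ within $v+\Lambda$, we may suppose that all its components $v_\rho$
are anisotropic. The stabilizer of $v$ in $G$ is the connected $\Ql$-group
$H=\prod\SO(v_\rho^\perp)$, and $\Gamma\cap H(\Ql)$ is Zariski dense in it. Since
the spaces $v_\rho^\perp$ have even dimension, some $\gamma\in\Gamma\cap H(\Ql)$
has $\dim\ker(\gamma-1)=|R|$.

On the other hand $\dim\ker(\gamma'-1)\ge|R|$ for every $\gamma'\in G$, because
the $V_\rho$ have odd dimension. So $\gamma'-1$ has constant rank for
$\gamma'\in G(\Ql)$ near $\gamma$, and its kernel varies continuously. This
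kernel therefore meets $v+\Lambda$ for all $\gamma'$ sufficiently near $\gamma$.
\end{proof}

Finally we need a normal form for quaternion algebras. Let $E\subset S$ be a nodal
curve. We say that a reduced curve $D$, having no component in common with $E$,
is \emph{well placed} if it is nodal off $E$, is smooth at each point of
$D\cap E$, is simply tangent to $E$ wherever it meets the smooth locus of $E$, and
is transversal to both branches at each node of $E$ that it contains.

\begin{lem}\label{normal}
Let $E\subset S$ be an ample nodal curve, and let $g$ be a unit on $S\setminus E$
with odd order along each component of $E$. Let $\beta\in\Br(S\setminus E)$ be
split by $F(\sqrt g)$. Then for every sufficiently large even $M$ there is
$f\in F^*$ such that $\beta=(g,f)_2$ and $\dv f=D-ME$ with $D$ well placed.
\end{lem}

\begin{proof}
Write $\beta=(g,f_0)_2$. Let $\pi\colon S'\to S$ be the normalization in
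$F(\sqrt g)$, with involution $\tau$. A curve outside $E$ along which $f_0$ has odd
order splits in $S'$, since $\beta$ is unramified there. The components of $E$
ramify. Hence $\dv f_0=\pi_*D_0$ for a Weil divisor $D_0$ on $S'$.

Let $D'=D_0+\frac M2\pi^*E+\dv h$ be a general member of
$|D_0+\frac M2\pi^*E|$, and put $f=f_0\,N(h)$ and $D=\pi_*D'$. Then
$\beta=(g,f)_2$ and $\dv f=D-ME$.

For large $M$ the sections of $\cO(D')$ separate $1$-jets at any two points. A
count of dimensions shows that, on the smooth locus of $S'$, the curve $D'$ is
smooth and meets $\tau D'$ transversally. At a point of the ramification curve
this means that the tangent to $D'$ is not an eigenline of $\tau$. So $D$ is
nodal off $E$, and it is smooth and simply tangent to $E$ at smooth points of $E$.

Over a node $x_1x_2=0$ of $E$, the completed local ring of $S'$ consists of the
even power series in $X_1,X_2$, where $x_i=X_i^2$, and $\tau$ changes the sign of
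$X_2$. If $D_0$ is Cartier there, then $D'$ avoids the point. Otherwise
$\cO(D')$ is the module of odd power series, and $D'$ is defined by
$c_1X_1+c_2X_2+\cdots$ with $c_1c_2\neq0$. Then $D$ is defined by
$c_1^2x_1-c_2^2x_2+\cdots$, as required.
\end{proof}

\section{Proof of the Main Theorem}

Let $S$ be a smooth projective surface over $k$ with function field $F$, and let
$E\subset S$ be an ample nodal curve with components $E_i$. For
$u\in H^0(S,\cO(mE))\subset F$ we define a function $T=T_u$ in one of two ways.

\smallskip
\noindent\textbf{Case I.} The integer $m$ is prime to $\ell$, $D=\emptyset$, and
$T_u=u$.

\smallskip
\noindent\textbf{Case II.} Here $\ell=2$. We are given a unit $g$ on
$S\setminus E$ whose order along each $E_i$ is $\equiv1\pmod n$, and a function
$f$ with $\dv f=D-ME$, where $M>0$, $n\mid M$ and $D$ is well placed. We put
\begin{equation}\label{T}
T_u=\frac{1+f^2-gu^n}{f}.
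\end{equation}

In both cases $U=S\setminus(E\cup D)$ is affine and $T_u$ is regular on $U$.

\begin{lem}\label{pencil}
In Case \textup{II}, let $C_\lambda\subset S\setminus E$ be the curve $f=\lambda$.
\begin{enumerate}
\item[(a)] For all but finitely many $\lambda\in k^*$, the curve $C_\lambda$ is
smooth and connected and $g$ is not a square in $k(C_\lambda)$.
\item[(b)] Let $\mathcal L$ be a rank one sheaf on $S\setminus E$ attached to the
Kummer cover $g^{1/n}$. Then the inertia group at $\lambda=0$ acts unipotently on
$H^1_c(C_\lambda,\mathcal L)$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the pencil spanned by $D$ and $ME$ as a proper family over the
$\lambda$-line. Its fibre at $0$ is $D$. The family is smooth along $D$ except at
the nodes, where it has the form $xy=\lambda$. So the general member is smooth,
and it is connected because it is ample. If $g$ were a square on the geometric
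generic fibre, it would be a square in $F$ times an element of $k(f)$. Its order
along $E_i$ would then be even, since $M$ is even. This proves (a).

The curves $C_\lambda$ are obtained by deleting the constant sections given by
$D\cap E$. These pass through smooth points of $D$, and $\mathcal L$ is tame along
them. Vanishing cycles at $\lambda=0$ therefore occur only at the nodes of $D$,
where $\mathcal L$ is lisse. Inertia acts trivially on these vanishing cycles,
which gives (b).
\end{proof}

Call $\lambda$ \emph{good} if it has the properties in (a). \emph{We add to the
assumptions of Case \textup{II} that $1$ and $-1$ are good.} This can be achieved
by multiplying $f$ by a constant.

Fix a point $P_0\in U$, with $f(P_0)\ne\pm1$ in Case II, and coordinates $x,y$ at
$P_0$. For each sign $\epsilon=\pm1$ fix a $2$-jet of $u$ at $P_0$ for which
\[
T_u\equiv2\epsilon+xy\pmod{\mathfrak m_{P_0}^3}.
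\]
In Case II this is possible because $1+f^2-2\epsilon f$ is a unit at $P_0$. Let
$\cP\subset H^0(S,\cO(mE))$ be the affine subspace of functions with the given
jet. The sign $\epsilon$ will be chosen in Lemma \ref{odd}.

We take $m$ so large that the elements of $\cP$, as sections of $\cO(mE)$, have
arbitrary $1$-jets at any $28$ distinct points of $S\setminus\{P_0\}$. In Case II
we also require that
\[
r_i:=mn-\operatorname{ord}_{E_i}(g)>2M\quad\text{for all }i.
\]
Note that $r_i\equiv-1\pmod n$.

Let $B_\pm\subset U$ be the curves $T_u=\pm2$. We call $u\in\cP$
\emph{admissible} if it satisfies the following conditions.
\begin{enumerate}
\item[(A1)] As a section of $\cO(mE)$, $u$ vanishes neither at a node of $E$ nor
at a point of $D\cap E$, and its zeros on $E$ are simple.
\item[(A2)] In Case II, the zeros of $gu^n-1$ on $D\setminus E$ are simple and are
not nodes of $D$, and the zeros of $u$ on $C_1$ and $C_{-1}$ are simple.
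\item[(A3)] The curves $B_\pm$ are smooth except at $P_0$ and, in Case II, at the
zeros of $u$ on $C_{\pm1}$.
\end{enumerate}
A count of conditions on $1$-jets shows that the general element of $\cP$ is
admissible. For (A2) and (A3) in Case II, note that $u\mapsto u^n$ is \'etale where
$u\neq0$, and that $u=0$ and $T_u=\pm2$ force $f=\pm1$.

For admissible $u$, the function $T_u$ has a pole of order prime to $\ell$ along
each $E_i$. Hence $L_u=F[w]/(\theta(w)-T_u)$ is a field. Let $\pi\colon Y_u\to S$
be the normalization of $S$ in $L_u$, let $Y_u^\circ=\pi^{-1}(U)$, and put
\[
V(u)=\ker\bigl[\pi_*\colon H^2(Y_u^\circ,\Ql(1))\to H^2(U,\Ql(1))\bigr].
\]

\begin{lem}\label{pure}
Let $u$ be admissible. Then $Y_u^\circ$ is the hypersurface $\theta(w)=T_u$ in
$U\times\A^1$. The restriction map identifies $V(u)$ with the kernel of $\pi_*$ on
$H^2(Y_u,\Ql(1))$, and this kernel injects into the cohomology of a resolution of
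$Y_u$. Moreover
\[
V(u)\otimes\Qb=\bigoplus_{\rho\in R}V_\rho(u),\qquad
V_\rho(u)=H^2_c(U,T_u^*\cC_\rho)(1),
\]
is an orthogonal sum of nondegenerate spaces for the cup product, and
$H^i_c(U,T_u^*\cC_\rho)=0$ for $i\neq2$.
\end{lem}

\begin{proof}
At each of its points the hypersurface is either \'etale over $U$ or locally of the
form $z^2=T\mp2$. Over $P_0$ this is $z^2=xy$. In Case II we have
$T\mp2=((f\mp1)^2-gu^n)/f$, so over a zero of $u$ on $C_{\pm1}$ it is
$z^2=x^2-y^n$. Thus the hypersurface is normal, with toric singularities.

Next we check that every $P\in E\cup D$ is of one of the types of Lemma
\ref{local}. In Case I, $P$ is of type (4) if the section $u$ vanishes at $P$, and
of type (1) otherwise. In Case II put $s=gu^n$. There are three possibilities.

If $P\in D\setminus E$, then $1/T=f/(1+f^2-s)$. So $P$ is of type (1) if
$s(P)\ne1$, and of type (4) if $s(P)=1$.

Suppose $P\in E$ and the section $u$ does not vanish at $P$. Since $r_i>2M$, the
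function $(1+f^2)/s$ is regular and vanishes at $P$. Hence $1/T$ is a unit times
$f/s$, and its divisor near $P$ is $D+\sum(r_i-M)E_i$. Here
$r_i-M\equiv-1\pmod n$ and $D$ is well placed, so $P$ is of type (1), (2) or (3).

Suppose $P\in E_i$ and the section $u$ vanishes at $P$. By (A1), local equations
$x$ of $E_i$ and $y$ of this section are coordinates, and $P\notin D$. After
multiplying $y$ by a unit we have
\[
T=\frac{1+f^2}{f}\Bigl(1-\frac{s}{1+f^2}\Bigr)
 =c\,x^{-M}\bigl(1-y^n/x^{r_i-2M}\bigr).
\]
This is type (5).

So $Y_u$ is rationally smooth everywhere, and $\pi$ is bijective over
$S\setminus U$. Write $\pi_*\Ql=\Ql\oplus\mathcal N$, where $\mathcal N$ is the
kernel of the trace. The stalks of $\mathcal N$ on $S\setminus U$ vanish, so
$H^i_c(U,\mathcal N)=H^i(S,\mathcal N)$. By duality
$H^i(S,\mathcal N)=H^i(U,\mathcal N)$. These groups vanish for $i>2$ since $U$ is
affine, and then for $i<2$ by duality. Finally
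$\mathcal N\otimes\Qb=\bigoplus T_u^*\cC_\rho$ on $U$, and the summands are
orthogonal for the trace form, because the $\rho$ are self-dual and distinct.
\end{proof}

\begin{lem}\label{odd}
For a suitable choice of $\epsilon$, the space $V_\rho(u)$ has odd dimension for
all $\rho\in R$ and all admissible $u$.
\end{lem}

\begin{proof}
The monodromy of $T_u^*\cC_\rho$ has order prime to $p$. So its Euler
characteristic can be computed from the ranks on the strata \cite{Il}, and Lemma
\ref{pure} gives
\[
\dim V_\rho(u)=
\begin{cases}
2\chi_c(U)-\chi_c(B_+)-\chi_c(B_-)&\text{if }\dim\rho=2,\\
\chi_c(U)-\chi_c(B_-)&\text{if }\dim\rho=1.
\end{cases}
\]
Each singular point of $B_\pm$ has two branches; in Case II recall that $n$ is
even. Hence $\chi_c(B_\pm)$ is congruent modulo $2$ to the number of singular
points plus the number of places at infinity.

By Lemma \ref{local}, $B_\pm$ has one place at infinity for each point of type (4)
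or (5), and no others. The number of these points is
$mE^2+\sum r_iE_i\cdot D$, where the sum is omitted in Case I. The number of
singular points other than $P_0$ is $mE\cdot D$. Thus there is an integer $N$,
independent of $u$ and $\epsilon$, such that
\[
\chi_c(B_\epsilon)\equiv N+1,\qquad\chi_c(B_{-\epsilon})\equiv N\pmod2 .
\]
So $\dim V_\rho(u)$ is always odd when $\dim\rho=2$. The set $R$ contains at most
one character, and one of the two signs makes the corresponding dimension odd.
\end{proof}

We fix this $\epsilon$. By generic base change \cite{DF}, there is a dense open
set $\cP^\circ\subset\cP$ of admissible elements over which the cohomology groups
of the $Y_u^\circ$, with and without compact supports and with coefficients
$\Zl$, are the stalks of lisse sheaves. We choose a finite field
$\F_q\supset\mu_{2n}$ over which all our data are defined. By Lemma \ref{pure}, the
spaces $V(u)$ and $V_\rho(u)$ form lisse sheaves $V$ and $V_\rho$ on
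$\cP^\circ_{\F_q}$. They are pure of weight $0$ and carry nondegenerate symmetric
pairings.

Let $Q=q^\nu$, and let $\varphi_\rho\colon\F_Q\to[-2,2]$ be the trace function of
$\cC_\rho$. We give $\cP(\F_Q)$ the uniform probability measure, with expectation
$\mathbf E$, and put
\[
X_\rho(u)=\frac1Q\sum_{P\in U(\F_Q)}\varphi_\rho(T_u(P)).
\]
For $u\in\cP^\circ(\F_Q)$ this is the trace of Frobenius on $V_\rho(u)$. The values
$u(P)$, $P\ne P_0$, are uniformly distributed in $\F_Q$, and any $28$ of them are
independent. Implied constants below do not depend on $Q$.

\begin{lem}\label{mean}
We have $\mathbf E(X_\rho)=O(Q^{-1/2})$.
\end{lem}

\begin{proof}
The term $P=P_0$ contributes $O(1/Q)$, so we may treat it like the others. By
\eqref{acyc} we have $\sum_t\varphi_\rho(t)=0$, which settles Case I.

In Case II, let $\lambda=f(P)$. We count the solutions $y$ of
$g(P)y^n=1+\lambda^2-\lambda t$ by means of the characters $\psi$ of $\F_Q^*$ with
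$\psi^n=1$. The trivial character contributes nothing, and we find
\[
\mathbf E(X_\rho)=\frac1{Q^2}\sum_{\psi\ne1}\ \sum_{\lambda\in\F_Q^*}
I_\psi(\lambda)J_\psi(\lambda)+O(1/Q),
\]
where
\[
I_\psi(\lambda)=\sum_{P\in C_\lambda(\F_Q)}\psi^{-1}(g(P)),\qquad
J_\psi(\lambda)=\sum_{t\in\F_Q}\psi(1+\lambda^2-\lambda t)\,\varphi_\rho(t).
\]

For good $\lambda$, the number $-I_\psi(\lambda)$ is the trace of Frobenius on a
space $\mathcal I_\lambda=H^1_c(C_\lambda,\mathcal L)$ as in Lemma \ref{pencil}.
For $\lambda\neq\pm1$, the sheaf defining $J_\psi(\lambda)$ has nontrivial scalar
monodromy at $t=\lambda+\lambda^{-1}$. So $-J_\psi(\lambda)$ is the trace on its
$H^1_c$, which is a direct summand $\mathcal J_\lambda$ of
$H^1_c(\Phi_\lambda,\Qb)$ for the affine curve
\[
\Phi_\lambda\colon\quad y^n=1+\lambda^2-\lambda\,\theta(w).
\]
Both spaces have weights at most $1$. Since $\pm1$ are good, each of the finitely
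many excluded values of $\lambda$ contributes $O(Q^{3/2})$. The same is true of
the finitely many further values at which $\mathcal I$ or $\mathcal J$ fails to be
lisse. By \cite{De}, the remaining values also contribute $O(Q^{3/2})$ in total,
provided $\mathcal I\otimes\mathcal J$ has no geometric coinvariants.

To verify this we use the inertia group at $\lambda=0$. It acts unipotently on
$\mathcal I$, by Lemma \ref{pencil}(b). Put $\lambda=\mu^n$ and $w=w'/\mu$. Then
$\Phi_\lambda$ becomes $y^n=1+\mu^{2n}-\mu^n\theta(w'/\mu)$, which at $\mu=0$ is
the Fermat curve $y^n=1-w'^n$. Near $\mu=0$ the projective closures are smooth and
transversal to the line at infinity. So inertia acts on $H^1_c(\Phi_\lambda)$
through the automorphisms $w'\mapsto\zeta w'$, $\zeta^n=1$, of the affine Fermat
curve. The quotient of that curve by these automorphisms is $\A^1$, which has no
$H^1_c$. Hence a generator of tame inertia does not have the eigenvalue $1$ on
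$\mathcal J$, nor on $\mathcal I\otimes\mathcal J$.
\end{proof}

\begin{prop}\label{big}
Each $V_\rho$ has odd rank at least $5$, and the geometric monodromy group of $V$
contains $\prod_\rho\SO(V_\rho)$.
\end{prop}

\begin{proof}
Let $P\ne P_0$, with $f(P)\neq\pm1$ in Case II. This excludes $O(Q)$ of the
$Q^2+O(Q^{3/2})$ points of $U(\F_Q)$. The map $\A^1\to\A^1$ sending $u(P)$ to
$T_u(P)$ is either the identity or is totally ramified over
$f(P)+f(P)^{-1}\ne\pm2$. So the pull-back of the dihedral cover by this map is
geometrically connected. By Weil's bound, $\varphi_\rho(T_u(P))$ has mean
$O(Q^{-1/2})$, and its covariance with $\varphi_{\rho'}(T_u(P))$ is
$\delta_{\rho\rho'}+O(Q^{-1/2})$, uniformly in $P$.

Now centre the summands of the $X_\rho$ and expand a joint moment of order
$d\le28$. By independence, a term vanishes if some point occurs in it only once.
The terms with fewer than $d/2$ distinct points contribute $O(1/Q)$ in total. In
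the remaining terms the points occur in pairs, and their sum tends to the
corresponding moment of independent standard Gaussian variables. By Lemma
\ref{mean} the $X_\rho$ themselves have the same limiting moments.

The complement of $\cP^\circ(\F_Q)$ has probability $O(1/Q)$, and the $28$th
moments are bounded. By H\"older's inequality, the limiting moments of order at
most $26$ are unchanged when we restrict to $\cP^\circ(\F_Q)$. Lemmas \ref{odd}
and \ref{moments} complete the proof.
\end{proof}

We can now split Brauer classes.

\begin{thm}\label{split}
Assume \textup{(H)}. In either Case \textup{I} or Case \textup{II}, let $m$ be
large as above, and let $\xi\in\Br(U)$ satisfy $n\xi=0$. Then $L_u$ splits $\xi$
for some admissible $u\in\cP(k)$.
\end{thm}

\begin{proof}
Fix $u_0\in\cP^\circ(k)$. By Lemma \ref{affine} we have $\xi=\kappa(\eta/n)$ with
$\eta\in H^2(U,\Zl(1))$, and $\eta=\pi_*\omega$ with
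$\omega\in H^2(Y_{u_0}^\circ,\Zl(1))$. Since $\pi$ has degree $n$, the class
\[
v=\tfrac1n\,\pi^*\eta-\omega
\]
lies in $V(u_0)$. Let $\Lambda\subset V(u_0)$ be the lattice of classes coming from
$H^2(Y_{u_0}^\circ,\Zl(1))$.

Transport along a path in $\cP^\circ_k$ from $u_0$ to $u$ preserves $\pi^*\eta$ and
takes integral classes to integral classes. So the transport $v'$ of any element of
$v+\Lambda$ satisfies
\begin{equation}\label{kappa}
\kappa(v')=\kappa(\pi^*\eta/n)=\xi_{L_u}.
\end{equation}

Let $\Gamma$ be the image of $\pi_1(\cP^\circ_{\F_q},u_0)$ in
$\operatorname{GL}(V(u_0))$. By Proposition \ref{big} and Lemma \ref{fixed}, there
is a nonempty open subset of $\Gamma$ each element of which fixes a vector in
$v+\Lambda$. By the Chebotarev density theorem this subset contains a Frobenius
element. That is, there are a point $u\in\cP^\circ(k)$, a path from $u_0$ to $u$,
and an element of $v+\Lambda$ whose transport $v'\in V(u)$ is fixed by the
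Frobenius of $\F_q(u)$.

By Lemma \ref{pure}, $v'$ extends to a Frobenius-invariant class on $Y_u$. By (H),
the pull-back of this class to a resolution of $Y_u$ is a $\Ql$-linear combination
of divisor classes. Hence $\kappa(v')=0$, and \eqref{kappa} gives $\xi_{L_u}=0$.
\end{proof}

For $u$ as in the theorem, let $a$ be a root of $a^2-T_ua+1=0$. The function
$T_u^2-4$ vanishes to order one along $B_+$, so $F'=F(a)$ is a quadratic extension
of $F$. The field $F'(a^{1/n})$ contains a root $a^{1/n}+a^{-1/n}$ of
$\theta(w)=T_u$, and so it splits $\xi$. Therefore $\xi_{F'}=(a,b)_n$ for some
$b\in F'^*$, and
\begin{equation}\label{twice}
2\xi=\cores_{F'/F}(a,b)_n .
\end{equation}

\begin{proof}[Proof of the Main Theorem]
The groups $F^*/F^{*n}$ and $\Br(F)[n]$, and the symbol pairing between them,
decompose into primary parts. So we may suppose that $n>1$ is a power of $\ell$.
Let $\alpha\in\Br(F)$ satisfy $n\alpha=0$. Choose a smooth projective model $S$ on
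which the ramification curve of $\alpha$ is nodal. Adding a general sufficiently
ample curve, we obtain an ample nodal curve $E$ with $\alpha\in\Br(S\setminus E)$.

If $\ell$ is odd, apply Theorem \ref{split} in Case I to
$\xi=\frac{n+1}2\alpha$. Then $\alpha=2\xi$ is a symbol, by \eqref{twice} and
Lemma \ref{cor}.

Now let $\ell=2$, and put $\beta=\frac n2\alpha$. We first apply Theorem
\ref{split} in Case I to $\beta$, with $2$ in place of $n$ and with
$m\equiv-1\pmod n$. There $\theta(w)=w^2-2$, so we obtain an admissible $u$ such
that $\beta$ is split by $F(\sqrt g)$, where $g=u+2$. We have $\dv g=E'-mE$, with
$E'$ the closure of $B_-$. By (A1), (A3) and the choice of the jet at $P_0$, the
ample curve $E+E'$ is nodal. The order of $g$ along each of its components is
$\equiv1\pmod n$. We replace $E$ by $E+E'$.

Lemma \ref{normal}, applied with $M$ a large multiple of $n$, gives $f$ such that
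$\beta=(g,f)_2$ and $\dv f=D-ME$ with $D$ well placed. After multiplying $f$ by a
constant, which does not change $(g,f)_2$, we are in Case II.

The class $\alpha-(g,f)_n$ lies in $\Br(U)$. It is killed by $n/2$, because
$\frac n2(g,f)_n=(g,f)_2=\beta$. By Lemma \ref{affine}(a) it equals
$\kappa(2\eta/n)$ for some $\eta\in H^2(U,\mathbb Z_2(1))$. Putting
$\xi=\kappa(\eta/n)$, we get
\[
\alpha=(g,f)_n+2\xi,\qquad \xi\in\Br(U),\quad n\xi=0 .
\]
Apply Theorem \ref{split} in Case II to $\xi$, and let $u$, $F'$, $a$ and $b$ be as
in \eqref{twice}. By \eqref{T} we have $1-T_uf+f^2=gu^n$. So Lemma \ref{cor} gives
\[
\cores_{F'/F}(a,1-fa)_n=(gu^n,f)_n=(g,f)_n .
\]
Adding \eqref{twice}, we obtain
\[
\alpha=\cores_{F'/F}\bigl(a,\,(1-fa)\,b\bigr)_n ,
\]
which is a symbol by Lemma \ref{cor}.
\end{proof}

\section{Concluding Remarks}

Hypothesis (H) is used only at the end of the proof of Theorem \ref{split}.
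Without it, the argument shows that $\xi_{L_u}$ is the image under $\kappa$ of a
Tate class on a surface over a finite field. By the proof of Lemma \ref{fixed}, we
may arrange that Frobenius has a one-dimensional fixed space on each $V_\rho(u)$.
So the Main Theorem needs the Tate conjecture only for these lines, whose
existence is forced by the sign of the functional equation.

The method uses the finiteness of the constant fields, and it gives no bound for
the degrees of the two functions in the final symbol. For this reason it says
nothing about surfaces over $\mathbb C$. It also requires extensions of the
constant field. For a surface $X$ over $\F_q$ it shows, under (H), only that an
element of $\Br(X)$ of order $n$ becomes a symbol over some $\F_{q^\nu}$.

We have not treated characteristic $2$, nor the cyclicity of division algebras of
degree divisible by $p$, since in both cases the covers become wildly ramified.
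Nor do we treat curves over number fields, where we know no substitute for the
Chebotarev theorem on the parameter space $\cP^\circ$.

\end{document}
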